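\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\real{\mathbb{R}}
\def\dist{\mathrm{dist}}
\def\osc{\mathop{\mathrm{osc}}}
\def\V{\mathcal{V}}
\def\Y{\mathcal{Y}}
\def\T{\mathcal{T}}
\def\E{\mathbb{E}}
\def\m{\mathsf{m}}
\def\av{\mathbf{a}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Stable exponential mixing]{Stable exponential mixing for time-one maps of quarter-pinched geodesic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We study diffeomorphisms close to the time-one map of a bunched contact Anosov flow in any dimension, such as the geodesic flow of a closed manifold with strictly quarter-pinched negative curvature. The main result says that each of them has a unique physical measure, which is exponentially mixing. The perturbation need not be generic or volume preserving, and nothing is assumed about its center Lyapunov exponent.
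\end{abstract}
\maketitle

\section{Introduction}
The time-one map of a geodesic flow in negative curvature is the classical example of a partially hyperbolic diffeomorphism. It is exponentially mixing by the theorems of Dolgopyat \cite{Do98} and Liverani \cite{Li}, and its volume preserving perturbations are mixing \cite{GPS,BW}. This paper concerns the question whether exponential mixing survives every small perturbation, conservative or not. See \cite{Wi} and the introduction of \cite{TZ26} for the background.

Two kinds of partial answers are known. For surfaces, Dolgopyat \cite{Do04} proved that the perturbed maps along a generic one-parameter family have a unique physical measure with non-zero center exponent, and exponential mixing holds when the center is mostly contracting \cite{Do00}. Recently Tsujii and Zhang \cite{TZ26} obtained exponential mixing on a whole neighborhood of the time-one map of a \emph{generic} volume preserving Anosov flow in dimension \emph{three}. Their condition, introduced in \cite{Ts18}, asks the bundle $E^s\oplus E^u$ to oscillate, and so it excludes contact flows. We treat whole neighborhoods of contact flows, in all dimensions, under a bunching condition.

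As in \cite{Ts12,TZ26}, the heart of the matter is the evolution of wave packets with high frequency in the center direction. Two packets on nearby unstable leaves differ by a phase, which measures the non-integrability of $E^s\oplus E^u$. For a contact flow this phase is governed by the symplectic form. After perturbation, other terms accumulate at small scales and may cancel the symplectic one. We therefore have no uniform lower bound for the rate of cancellation, and cannot play that rate against the distortion of volume. Instead we count the orbits along which cancellation fails. The phases lie, up to negligible errors, in finite dimensional spaces. We deduce that an orbit with few cancellations is nearly determined by its end point, so that such orbits have exponentially small probability however weak each cancellation is.

Several ingredients are adapted from earlier work. The finite dimensional spaces are higher order versions of the templates of \cite{Ts18,TZ23,EPZ}. The majorant in Section \ref{s:high} is a variant of Dolgopyat's \cite{Do98}, in the quadratic form used in \cite{DJ}. The counting is of Erd\H{o}s--Kahane type \cite{PSS}; compare also the use of sparse sets of exceptional frequencies in \cite{Kh}.

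\section{The main result}
Let $M$ be a closed connected Riemannian manifold of dimension $2d+1$. Let $\varphi^t$ be a $C^\infty$ contact Anosov flow on $M$, that is, an Anosov flow which is the Reeb flow of a contact form. We say that $\varphi^t$ is \emph{bunched} if, for some $T>0$,
\begin{equation}\label{bunch}
\|D\varphi^T|_{E^u_p}\|\cdot\|(D\varphi^T|_{E^u_p})^{-1}\|^2<1\qquad\text{for all }p\in M.
\end{equation}
This holds for the geodesic flow of any closed manifold whose sectional curvatures lie in $(-4,-1]$.

Diffeomorphisms near $\varphi^1$ are partially hyperbolic. We write $B_R(p)$ for the ball of radius $R$ about $p$ in the strong unstable leaf $W^u(p)$. An invariant probability measure is \emph{$u$-Gibbs} if its conditional measures on these leaves are absolutely continuous.

\begin{theorem}\label{th:main}
Let $\varphi^t$ be a bunched contact Anosov flow. There exist an integer $r$ and a neighborhood $\mathcal U$ of $\varphi^1$ in $\mathrm{Diff}^r(M)$ such that every $f\in\mathcal U$ has a unique $u$-Gibbs measure $\mu$. For each $a\in(0,1]$ there are $C,\gamma>0$, depending on $f$ and $a$, such that
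\begin{equation}\label{main}
\left|\int_{W^u(p)} g\cdot u\circ f^n-\int_{W^u(p)}g\cdot\int u\,d\mu\right|\le Ce^{-\gamma n}\|g\|_{C^a}\|u\|_{C^a}
\end{equation}
for all $n\ge0$, $p\in M$, $u\in C^a(M)$ and $g\in C^a(W^u(p))$ supported in $B_1(p)$.
\end{theorem}

In a foliation box, both $\mu$ and the volume have uniformly H\"older conditional densities on unstable plaques. Also, for almost every point, all limits of the empirical measures are $u$-Gibbs. (See \cite{PS} and \cite[Ch.~11]{BDV}.) Hence we obtain

\begin{corollary}
For $f\in\mathcal U$, the basin of $\mu$ has full volume. If $\mu'$ is either $\mu$ or the normalized volume, then
\[
\left|\int v\cdot u\circ f^n\,d\mu'-\int v\,d\mu'\int u\,d\mu\right|\le Ce^{-\gamma n}\|u\|_{C^a}\|v\|_{C^a}.
\]
\end{corollary}

Unlike \cite{TZ26}, we do not claim that $\gamma$ is uniform on $\mathcal U$.

The paper is organized as follows. Section \ref{s:local} collects facts on holonomies. In Section \ref{s:finite} we construct the finite dimensional spaces and a compact invariant set $Z$ on which they behave uniformly. Section \ref{s:twist} gives a polynomial lower bound for the non-integrability on $Z$. In Section \ref{s:FBI} we introduce a Markov chain and an FBI transform along the center leaves. The main estimate, for wave packets near $Z$, is proved in Section \ref{s:high}. We finish by a coupling argument in Section \ref{s:end}.

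\section{Local properties of the perturbed map}\label{s:local}
\subsection{Invariant foliations}
It suffices to prove the theorem for a fixed iterate of $f$. Choose the metric so that the flow has unit speed. The contact structure puts $E^s$ and $E^u$ in duality. So, by (\ref{bunch}), after passing to an iterate we have a continuous function $\lambda\ge e^{\lambda_0}>1$ and a constant $\chi<2$ such that, for unit vectors $v^\bullet\in E^\bullet$,
\begin{equation}\label{rates}
\lambda\le\|Df v^u\|\le\lambda^{\chi},\qquad \lambda^{-\chi}\le\|Dfv^s\|\le\lambda^{-1},\qquad e^{-\epsilon}\le\nu:=\|Dfv^c\|\le e^{\epsilon}.
\end{equation}
Here $\epsilon$ tends to $0$ as $\mathcal U$ shrinks. Put $\lambda_n(p)=\prod_{0\le j<n}\lambda(f^jp)$.

A constant is called \emph{uniform} if it is independent of $f\in\mathcal U$. We take $r$ large, and then $\mathcal U$ small, in terms of finitely many uniform constants. Unless stated otherwise, $C$, $c>0$ and the constants in $O(\cdot)$ may depend on $f$. ``Smooth'' means of class $C^{r'}$, where $r'$ is as large as needed when $r$ is large.

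We use the following standard facts \cite{HPS,PSW}. There are invariant foliations $W^u$, $W^s$, $W^c$, $W^{cu}$, $W^{cs}$ with smooth leaves, which depend continuously on the point and on $f$. The invariant bundles and the holonomies of $W^u$ and $W^s$ are H\"older, with a uniform exponent $\theta\in(0,1)$ independent of $r$. Since $\epsilon$ is small, $W^s$ is a smooth foliation inside each leaf of $W^{cs}$, and $W^u$ inside each leaf of $W^{cu}$, with derivatives continuous on $M$.

Let $\gamma_x:\real\to W^c(x)$ be the oriented unit speed parametrization with $\gamma_x(0)=x$. For $x'\in W^{cs}_{loc}(x)$, we define the \emph{center offset} $z(x,x')\in\real$ by
\[
\gamma_x(z(x,x'))\in W^s_{loc}(x').
\]
Thus $z(fx,fx')=\nu(x)z(x,x')+O(z(x,x')^2)$. The derivative of a holonomy between center leaves is an infinite product of ratios of values of $\nu$. It follows that the stable holonomy takes $\gamma_{x'}(t)$ to $\gamma_x(\tau(t))$, where
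\begin{equation}\label{hol}
\tau(0)=z(x,x'),\qquad \tau'(t)=1+O\big((\dist(x,x')+|t|)^\theta\big).
\end{equation}
For $x\in W^u(p)$, the unstable holonomy $W^c(p)\to W^c(x)$ has derivative
\[
c_p(x)=\prod_{j\ge1}\nu(f^{-j}x)/\nu(f^{-j}p)
\]
at $p$. This is a H\"older function of $(p,x)$ for $x\in B_R(p)$.

\subsection{Nearby unstable leaves}
If $\dist(p,p')\le\sigma$ with $\sigma$ small, the center-stable holonomy $h=h_{p,p'}:B_R(p)\to W^u(p')$ is defined. We have
\begin{equation}\label{drift}
\dist(f^jx,f^jhx)\le Ce^{\epsilon j}\sigma^\theta
\end{equation}
as long as the right hand side is small. The map $h$ may fail to be absolutely continuous, and we use the following substitute.

\begin{lemma}\label{lm:hol}
Let $A$ be a uniform constant and $N\le A\log(1/\sigma)$. For small $\sigma$, there is an embedding $h_N:B_R(p)\to W^u(p')$ such that, for $0\le j\le N$, the map $f^jh_Nf^{-j}$ moves points by at most $\sigma^{\theta/2}$ and has Jacobian $1+O(\sigma^c)$. Moreover $f^Nh_Nx$ and $f^Nhx$ are within $\sigma^{\theta/2}$ of each other in their unstable leaf.
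\end{lemma}
\begin{proof}
By (\ref{drift}) and H\"older continuity of $E^u$, the leaf $f^NW^u(p')$ is a $C^1$-small normal graph over $f^NB_R(p)$. Let $h_N$ be the graph map conjugated by $f^N$. The distance bounds follow from (\ref{drift}) and backward contraction of unstable leaves. The Jacobian is the product of that of the graph map and at most $N$ ratios of unstable Jacobians of $f$ at points $\sigma^{\theta/2}$ apart.
\end{proof}

\section{Finite dimensional spaces of phases}\label{s:finite}
\subsection{Invariant spaces of sections}
Since $\chi<2$, the unstable leaves carry complete smooth affine structures, depending continuously on the point, for which $f$ is affine \cite{Sa,KS}.

We consider vector bundles over $M$ with a linear action $f_*$ covering $f$. All data are smooth along unstable leaves, with derivatives continuous on $M$. Such a bundle is \emph{flat} if it has an $f_*$-invariant parallelism along each unstable leaf. It is \emph{filtered} if it has an invariant filtration with flat quotients.

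The bundles $E^u$, $L=E^{cu}/E^u$ and $Q=TM/E^{cu}$ are flat. For $E^u$ we use the affine structure. For $L$ and $Q$, the parallel transport from $p$ to $x$ is $\lim f_*^n\circ I\circ f_*^{-n}$, where $I$ is a smooth identification of nearby fibers. This limit is an infinite product whose $n$-th factor differs from the identity by $O(e^{(\chi-2)\lambda_0n})$, together with its derivatives in $x$. In particular $TM$ and its tensor bundles are filtered.

\begin{definition}
An \emph{admissible family} of sections assigns to each $p$ a finite dimensional space $\Y_p$ of smooth sections over $W^u(p)$, such that $\Y_p$ depends only on the leaf, $f_*\Y_p=\Y_{fp}$, and the spaces $\Y_p$ form a continuous vector bundle. An admissible family of functions $\V_p\subset C^0(W^u(p))$ is defined in the same way, with two changes: $\V_p$ contains the constants, and it is only required to be locally spanned by finitely many functions depending continuously on $p$.
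\end{definition}

\begin{lemma}\label{lm:sections}
For any $N_0$, a filtered bundle $\mathcal B$ has an admissible family of sections which realizes every $N_0$-jet of a section at every point.
\end{lemma}
\begin{proof}
For a flat bundle, take the polynomial sections of degree at most $N_0$. In general, let $\mathcal A\subset\mathcal B$ be the first step of the filtration, and let $\Y'$ be a family for $\mathcal B/\mathcal A$ given by induction. Choose a splitting $j:\mathcal B/\mathcal A\to\mathcal B$. For $y\in\Y'_p$, the difference $e(y)=f_*jy-jf_*y$ is a section of $\mathcal A$. Consider
\begin{equation}\label{series}
\Xi(y)=\sum_{k\ge0}D^N\big(f_*^k\,e(f_*^{-k-1}y)\big),
\end{equation}
where $D$ is the derivative in affine coordinates and parallel frames. On bounded sets, the $k$-th term and its derivatives are $O(C_1^ke^{-N\lambda_0k})$. Here $C_1$ bounds the growth rates of $f_*$ on $\mathcal A$ and of $f_*^{-1}$ on $\Y'$; it is uniform and independent of $N$. So the series converges for a uniform $N>N_0$, and its sum is an $N$-th derivative. Put
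\[
\Y_p=\{jy+s\mid y\in\Y'_p,\ s\text{ a section of }\mathcal A,\ D^Ns=\Xi(y)\}.
\]
This family is admissible because $\Xi(f_*y)=f_*\Xi(y)+D^Ne(y)$. It projects onto $\Y'_p$, and the kernel consists of the polynomial sections of $\mathcal A$ of degree less than $N$. Hence it realizes all $N_0$-jets.
\end{proof}

\subsection{Approximation of the center offset}
Let $q$ be close to $p$ and let $x\in B_R(p)$. Slide $h_{p,q}(x)$ along $W^s$ to $W^c(x)$, and then along $W^u$ to $W^c(p)$. We write the resulting point as $\gamma_p(\zeta_{p,q}(x))$.

\begin{proposition}\label{pp:approx}
For any uniform constant $A$, there is an admissible family of functions $\V$ with the following property. Given $R$, if $\sigma$ is small and $\dist(p,q)\le\sigma$, then some $b\in\V_p$ satisfies $|\zeta_{p,q}-b|\le\sigma^A$ on $B_R(p)$.
\end{proposition}
\begin{proof}
Fix $K>8A/\theta$. Let $\mathcal J$ be the manifold of $K$-jets of $d$-dimensional submanifolds of $M$, let $\hat f$ be the lift of $f$ to $\mathcal J$, and let $\hat x\in\mathcal J$ be the jet of $W^u(x)$ at $x$. Let $\mathcal B_x$ be the dual of the space of $K$-jets at $\hat x$ of functions on $\mathcal J$. The bundle $T_{\hat x}\mathcal J$ has an invariant filtration with quotients $TM$ and $\mathrm{Sym}^i(E^u)^*\otimes(TM/E^u)$, $1\le i\le K$. So $\mathcal B$ is filtered. Let $\Y$ be given by Lemma \ref{lm:sections}, with $N_0$ to be chosen.

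For $x\in W^u(p)$ we define a map $\Pi_{p,x}$ from a neighborhood of $\hat x$ in $\mathcal J$ to $W^c(p)$. Represent a jet by a submanifold depending smoothly on it, intersect this submanifold with $W^{cs}_{loc}(x)$, and slide the intersection point as above. Changing the representatives changes $\Pi_{p,x}$ by $O(\dist(\cdot,\hat x)^{K+1})$. Hence its $K$-jet at $\hat x$ is canonical. It is continuous in $(p,x)$, and $\Pi_{fp,fx}\circ\hat f=f\circ\Pi_{p,x}$ to order $K$. Let $\V_p$ be spanned by the constants and the functions
\[
x\mapsto\langle y(x),G\circ\Pi_{p,x}\rangle,\qquad y\in\Y_p,
\]
where $G$ runs over the $K$-jets at $p$ of functions on $W^c(p)$. Moving $p$ in its leaf composes $\Pi_{p,x}$ with a smooth holonomy. So $\V$ is admissible.

Take $k=\lfloor \kappa_0\log(1/\sigma)\rfloor$ with a small uniform $\kappa_0>0$, so that $f^{-k}p$ and $f^{-k}q$ are $\sigma^{1/2}$-close. Write $W^u(f^{-k}q)$ as a normal graph over $B_1(f^{-k}p)$, and let $\iota(x)\in\mathcal J$ be its jet at the point above $x$. The map $\iota$ has bounded derivatives, and $\dist(\iota(x),\hat x)\le C\sigma^{\theta/4}$ by interpolation. Evaluation of Taylor polynomials at $\iota(x)$ defines a section $s$ of $\mathcal B$ with bounded derivatives.

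Let $y\in\Y_{f^{-k}p}$ have the same $N_0$-jet as $s$ at $f^{-k}p$. Then, on $B_R(p)$,
\[
|f^k_*s-f^k_*y|\le CC_2^ke^{-N_0\lambda_0k},
\]
with $C_2$ uniform and independent of $N_0$. If $\kappa_0$ is small, the jet $\iota'(x)=\hat f^k\iota(f^{-k}x)$ of $W^u(q)$ is within $\sigma^{\theta/8}$ of $\hat x$, and $f_*^ks(x)$ is the evaluation at $\iota'(x)$ up to $O(\sigma^{K\theta/8})$. Therefore, for $G=\gamma_p^{-1}$,
\[
\zeta_{p,q}(x)=\langle f_*^ks(x),G\circ\Pi_{p,x}\rangle+O(\sigma^{K\theta/8}).
\]
Taking $N_0$ large, we may replace $s$ by $y$ in this formula.
\end{proof}

\subsection{The set $Z$}
Fix a set $Z$ which is minimal among the non-empty compact $f$-invariant unions of unstable leaves.

\begin{lemma}\label{lm:Z}
Let $\V$ be an admissible family of functions. Then $\dim\V_p$ is constant on $Z$. There are $R_0\ge1$ and $\kappa>0$ such that the following hold for each $R$, uniformly in $p\in Z$ and $b\in\V_p$.
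\begin{enumerate}
\item $\sup_{B_R(p)}|b|\le C\sup_{B_{R_0}(p)}|b|$.
\item $\osc_{B_R(p)}b\le C\inf_{t\in\real}\|b-t\|_{L^2(B_{R_0}(p))}$.
\item $\|b\|_{C^\kappa(B_R(p))}\le C\sup_{B_{R_0}(p)}|b|$.
\end{enumerate}
\end{lemma}
\begin{proof}
The dimension is lower semicontinuous. The subset of $Z$ where it is smallest is thus a compact invariant union of leaves, and so equals $Z$. Hence $\V|_Z$ is a continuous vector bundle. Restriction to $B_{R_0}(p)$ is injective on $\V_p$ for large $R_0$, and one $R_0$ works for all $p\in Z$ by compactness. Claims (1) and (2) follow from compactness of the unit sphere bundles of $\V$ and $\V/\real$.

The same compactness gives equicontinuity. So there is $n_0$ such that the oscillation of $b$ on $f^{-n_0}B_{R_0}(f^{n_0}p)$ is at most half of that on $B_{R_0}(p)$. Iterating this by invariance, at every point of the leaf, we get (3).
\end{proof}

\section{Non-integrability}\label{s:twist}
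Let $\alpha$ be the continuous $1$-form with kernel $E^s\oplus E^u$ and $\alpha(\gamma_x'(0))=1$. If $q$ is close to $p$, then $W^u(q)$ is the normal graph of a section $u$ of $TM/E^u$ over $B_R(p)$. The displacement from $x$ to $hx$ consists of a center arc of signed length $z=z(x,hx)$, followed by a stable arc starting at $\gamma_x(z)$. Hence
\begin{equation}\label{static}
\alpha(u(x))=z+O\big(\|u\|_{C^1}^2+\|u\|_{C^0}|z|^\theta\big).
\end{equation}

Consider the unperturbed flow for a moment. Then $\alpha$ is the contact form, and $E^u$, $E^s$ are $C^1$ by bunching \cite{Ha}. Let $q\in W^s(p)$ be at a small distance $t$ from $p$. We have $\|u\|_{C^1}=O(t)$ and $\alpha(u)=z+O(t^2)$. Since $\alpha$ vanishes on both leaves,
\[
d(\alpha(u))=-d\alpha(u,\cdot)+O(t^2)\quad\text{on }B_1(p).
\]
As $d\alpha$ pairs $E^s$ and $E^u$ non-degenerately, we conclude:
\begin{equation}\label{contact}
\text{both $\alpha(u)$ and $z$ take values $\ge ct$ and values $\le-ct$ on $B_1(p)$.}
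\end{equation}

\begin{lemma}\label{lm:cross}
There is $R_*$ such that, for $f\in\mathcal U$, any two unstable balls of radius $R_*$ contain points which lie on the same local stable leaf.
\end{lemma}
\begin{proof}
Fix one pair $p,q$ as in (\ref{contact}). The change of sign of $z$ persists for nearby pairs and nearby maps, and it forces $z$ to vanish somewhere. The flow is mixing, so its strong unstable foliation is minimal \cite{Pl}. Hence large unstable balls of $f$ pass near $p$ and near $q$.
\end{proof}

\begin{proposition}\label{pp:twist}
If $R_0$ is large, then for $p\in Z$ and $q\in W^s_{loc}(p)$ close to $p$,
\[
\sup_{x\in B_{R_0}(p)}|z(x,h_{p,q}x)|\ge c\cdot\dist(p,q)^{2/\theta}.
\]
\end{proposition}
\begin{proof}
Apply the construction of Lemma \ref{lm:sections} to $L\subset TM/E^u$, taking for $\Y'$ the parallel sections of $Q$. Since $\chi<2$, the series (\ref{series}) converges already for $N=2$. Call the resulting family $\Y^1$. Let $e_p$ be the parallel section of $L$ with $\alpha(e_p)=c_p$. The functions $\alpha(y)/c_p$, $y\in\Y^1_p$, form an admissible family $\V^1$.

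The space of $C^2$ sections $v$ over $B_1(p)$ with $\alpha(v(p))=0$ is the direct sum of the invariant subspaces
\[
\Y^0_p=\{y\in\Y^1_p\mid\alpha(y(p))=0\},\qquad \mathcal F_p=\{v\mid v(p)=0,\ \alpha_p\circ Dv(p)=0\}.
\]
Fix $\varsigma=(2-\chi)/10$. On $\Y_p^0\cong(E^u_p)^*\oplus E^s_p$ the action is triangular, and (\ref{rates}) gives
\begin{equation}\label{slow}
C^{-1}\lambda_n^{-\chi-\varsigma}\|y\|\le\|f_*^ny\|\le C\lambda_n^{-1+\varsigma}\|y\|.
\end{equation}
Take $y_1,\dots,y_d\in\Y^0_p$ projecting to a frame of $Q$. An element of $\mathcal F_p$ has the form $t_0e_p+\sum t_iy_i$, where $t_0$ vanishes to second order at $p$ and the other $t_i$ vanish at $p$. Hence
\begin{equation}\label{fast}
\|f_*^n|_{\mathcal F_p}\|\le C\lambda_n^{-2+\varsigma}.
\end{equation}
These constants are uniform.

Every sufficiently close pair on a stable leaf is of the form $(f^np,f^nq)$ with $\dist(p,q)\in[t_*,Ct_*]$, for a small uniform $t_*$. Let $u_n$ be the section describing $W^u(f^nq)$ over $B_1(f^np)$. Linearizing the graph transform and interpolating with the bounds for higher derivatives, we have, in the $C^2$ norm,
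\[
u_{n+1}=f_*u_n+O(\|u_n\|_{C^3}^2)=f_*u_n+O(\|u_n\|_{C^2}^{2-\varsigma}).
\]
By (\ref{static}), $\alpha(u_n(f^np))=O(\|u_n\|^2_{C^2})$. So the recursion is unaffected if we subtract from $u_n$ the corresponding multiple of $e_{f^np}$. Induction with (\ref{slow}) and (\ref{fast}) gives $\|u_n\|_{C^2}\le C\lambda_n^{-1+\varsigma}$, and the error at step $n$ is $O(\lambda_n^{-2+3\varsigma})$. We sum the $\mathcal F$-components of the errors forward by (\ref{fast}), and their $\Y^0$-components backward by (\ref{slow}). This yields $y\in\Y^0_p$ with
\begin{equation}\label{shadow}
u_n=f_*^ny+O(\lambda_n^{-2+4\varsigma}),
\end{equation}
again with a uniform constant.

Fix a large uniform $n_1$. For small $\mathcal U$, (\ref{contact}) and continuity in $f$ show that $\sup|\alpha(u_{n_1})|\ge ct_*\lambda_{n_1}^{-\chi}$, where $c$ is uniform and independent of $n_1$. This dominates the error in (\ref{shadow}). So $f_*^{n_1}y$ stays at a definite distance from the subspace $\mathcal N=\{y'\in\Y^0\mid\alpha(y')\equiv0\}$. As $\mathcal N$ is invariant, (\ref{slow}) gives
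\[
\dist(f_*^ny,\mathcal N)\ge c\lambda_n^{-\chi-\varsigma}\qquad(n\ge n_1).
\]

Now let $p\in Z$. By Lemma \ref{lm:Z} for $\V^1$, the left hand side is comparable to the supremum of $|\alpha(f_*^ny)|$ on $B_{R_0}(f^np)$. The estimate (\ref{shadow}) extends to this ball by applying a bounded number of iterates. Thus $\sup|\alpha(u_n)|\ge c\lambda_n^{-\chi-\varsigma}$ there for large $n$, and (\ref{static}) implies $\sup|z|^\theta\ge c\lambda_n^{-2}$. Since $\dist(f^np,f^nq)\le C\lambda_n^{-1}$, the proposition follows.
\end{proof}

\section{Wave packets along the center leaves}\label{s:FBI}
We fix $\V$ as in Proposition \ref{pp:approx} with $A=200/\theta^4$. We also fix $R_0$ and $\kappa$ for which Lemma \ref{lm:Z} and Proposition \ref{pp:twist} hold.

\subsection{A Markov chain}
Each unstable leaf has an affine volume, defined up to a factor. Put $R=R_0+2$. Let $s(p,\cdot)$ be the probability density, for this volume, proportional to $\min\{1,(R+1-\dist_{W^u}(p,\cdot))_+\}$, and set
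\[
S(p,q)=\int\frac{s(p,o)\,s(q,o)}{\int s(q',o)\,dq'}\,do.
\]
This is a symmetric Markov kernel on each leaf. The measure $S(p,dq)$ is supported in $B_{2R+2}(p)$. Its density for the Riemannian volume is H\"older in $(p,q)$, also across leaves, and is bounded below on $B_R(p)$.

Let $F=f^m$, where $m$ is a large integer that will depend on $f$. We consider the Markov chain
\[
p_0=p,\qquad q_j\sim S(p_j,\cdot),\qquad p_{j+1}=Fq_j,
\]
with transition operator $P$ and expectation $\E$. Let $\m_{p,k}$ be the law of $F^{-k}p_k$. It is supported in $B_{R_1}(p)$, where $R_1=4R+4$, and
\begin{equation}\label{markov}
P^kw(p)=\int w\circ F^k\,d\m_{p,k},\qquad \m_{p,k}=\E\,F^{-1}_*\m_{p_1,k-1}.
\end{equation}
In the setting of Lemma \ref{lm:hol}, each map $f^jh_Nf^{-j}$ intertwines the kernels $S$ on the two leaves up to $O(\sigma^c)$ in total variation. Summing over the steps, we obtain
\begin{equation}\label{TV}
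\|(h_N)_*\m_{p,k}-\m_{p',k}\|_{TV}\le C\sigma^c\qquad(1\le k\le N/m).
\end{equation}

\subsection{The transform}
Let $\psi\neq0$ be a real even function whose Fourier transform is smooth, non-negative and supported in $[-1,1]$. Let $\Lambda\ge2$ be a large constant. For a bounded function $w$ on $M$ and $\omega>0$, we define
\[
\T w(x,\omega)=\left(2^{-l}\int w(\gamma_x(t/\omega))\,\Lambda^{-1}\psi^{(l)}(t/\Lambda)\,e^{-it}\,dt\right)_{l\ge0}\in\ell^2.
\]
Each Schwartz seminorm of $\psi^{(l)}$ grows at most polynomially in $l$. So $\|\T w\|\le C\|w\|_\infty$. We include the derivatives of the window in order that translations act on the values of $\T w$. Indeed, by Taylor expansion,
\begin{equation}\label{shift}
\T w(\gamma_x(\beta/\omega),\omega)=U(\beta)\,\T w(x,\omega),\qquad U(\beta)=\exp\big(\beta(i-\mathsf D/\Lambda)\big),
\end{equation}
where $\mathsf D(v_l)_{l\ge0}=(2v_{l+1})_{l\ge0}$ has norm $2$.

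A frequency $\omega$ at $p$ is extended to $W^u(p)$ by $\omega(x)=\omega/c_p(x)$, and is carried to $fp$ as $\omega/\nu(p)$. These rules are compatible. So the chain lifts to a chain $(p_j,\omega_j)$.

\subsection{Averages of wave packets}
In the rest of this section and in the next, $\delta>0$ is small and
\[
\sigma=\delta^{\theta^4/20},\qquad J=J(\delta)=\lceil A_1m^{-1}\log(1/\delta)\rceil,
\]
where $A_1$ is a large uniform constant. We fix a real function $w$ with
\begin{equation}\label{w}
|w|\le1,\qquad \mathrm{Lip}(w)\le\delta^{-2},
\end{equation}
and put $w_k=w\circ F^k$ for $J\le k\le2J$. All frequencies will lie in $[\delta^{-\theta/3},\delta^{-4}]$. Terms $O(\delta^c)$ may depend on $m$ and $\Lambda$, but not on $w$. Define
\begin{align*}
\av_k(p,\omega)&=\int\T w_k(x,\omega(x))\,d\m_{p,k}(x),\\
A_k^*(p,\omega)&=\sup_{\|g\|_{C^\kappa(B_{R_1}(p))}\le1}\left\|\int g(x)\,\T w_k(x,\omega(x))\,d\m_{p,k}(x)\right\|.
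\end{align*}

\begin{lemma}\label{lm:rec}
For $J<k\le2J$,
\begin{align*}
\av_k(p,\omega)&=\E\,\av_{k-1}(p_1,\omega_1)+O(\delta^c),\\
A^*_k(p,\omega)&\le\E\|\av_{k-1}(p_1,\omega_1)\|+\vartheta\,\E A^*_{k-1}(p_1,\omega_1)+O(\delta^c),
\end{align*}
where $\vartheta=Ce^{-\kappa\lambda_0m}$ and $C$ is independent of $m$.
\end{lemma}
\begin{proof}
The map $F$ is linear on center arcs up to a quadratic error. Changing variables in the definition of $\T$, we get $\T w_k(x,\omega)=\T w_{k-1}(Fx,\omega')+O(\delta^c)$, where $\omega'$ is the transported frequency. With (\ref{markov}) this proves the first claim. For the second, write $g=g(q_0)+(g-g(q_0))$. The function $(g-g(q_0))\circ F^{-1}$ has $C^\kappa$ norm at most $\vartheta$ on $B_{R_1}(p_1)$.
\end{proof}

\begin{lemma}\label{lm:transport}
Suppose $\dist(p,p')\le\sigma^{\theta/2}$ and $\omega'/\omega=1+O(\delta^c)$. Suppose also that $\beta(x)=\omega(x)z(x,h_{p,p'}x)$ satisfies $|\beta|\le1$ on $B_{R_1}(p)$. Then
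\[
\av_k(p',\omega')=\int U(\beta(x))\,\T w_k(x,\omega(x))\,d\m_{p,k}(x)+O(\delta^c).
\]
\end{lemma}
\begin{proof}
Up to $O(\delta)$, only center arcs of length $\delta^{\theta/4}$ contribute to $\T$. Take $N=\lfloor A_2\log(1/\delta)\rfloor$ with a uniform $A_2\gg A_1$. By (\ref{TV}), we may compute $\av_k(p',\omega')$ by evaluating its integrand at $h_Nx$ and integrating against $\m_{p,k}$.

The center arcs through $h_Nx$ and $hx$ lie in one center-unstable leaf, and are still short and close after $N$ iterates. So they agree, as parametrized curves, up to $O(e^{-\theta\lambda_0N})$. Since $\mathrm{Lip}(w_k)\le\delta^{-2}\|Df\|^{2mJ}$, we may replace $h_Nx$ by $hx$.

Finally, $w_k$ varies by at most $C\delta^{-2}e^{-\lambda_0mJ}\le\delta$ on local stable leaves, and $\omega'(hx)/\omega(x)=1+O(\delta^c)$. We change variables by the stable holonomy, using (\ref{hol}), and apply (\ref{shift}).
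\end{proof}

\section{The high frequency estimate}\label{s:high}
This section is devoted to the proof of

\begin{proposition}\label{pp:high}
For suitable $A_1$, $m$ and $\Lambda$, the following holds. If $\dist(p,Z)\le\delta$ and $\delta^{-\theta/2}\le\omega\le\delta^{-3}$, then $\|\av_{2J}(p,\omega)\|\le C\delta^c$.
\end{proposition}

We run the chain from $(p,\omega)$ for $J$ steps. With each path we associate the true orbit $y_j=F^{j-J}p_J$, $0\le j\le J$. Then
\begin{equation}\label{yq}
y_j\in B_{R_1}(p_j),\qquad \dist(y_j,q_j)\le R_1e^{-\lambda_0m}\quad(j<J).
\end{equation}
Since $\epsilon$ is small, (\ref{drift}) shows that each $y_j$ is within $\delta^{\theta/2}$ of $Z$. For the same reason, the frequencies stay in $[\delta^{-\theta/3},\delta^{-4}]$. In this section, a constant $C$ is independent of $m$ and $\Lambda$ unless it is written $C_m$ or multiplies a power of $\delta$.

\subsection{A majorant}
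Put $\Phi_k=\max\{\|\av_k\|,A_k^*/4\}$ and
\[
\Theta=\Theta_k(p,\omega)=\big(\E\,\Phi_{k-1}(p_1,\omega_1)^2\big)^{1/2}.
\]
If $\vartheta\le1/4$, Lemma \ref{lm:rec} gives $\|\av_k\|\le\Theta+O(\delta^c)$ and $A^*_k/4\le\Theta/2+O(\delta^c)$. In particular
\begin{equation}\label{sub}
\Phi_k^2\le\Theta^2+O(\delta^c).
\end{equation}
Let $\eta>0$ be small. Let $c_0>0$ be smaller than all the exponents $c$ in the error terms of Lemmas \ref{lm:rec} and \ref{lm:transport} and of the next subsection. We call $(p,\omega)$ \emph{$k$-resonant} if
\[
\Phi_k(p,\omega)^2>(1-\eta)\Theta^2+\delta^{c_0}.
\]
In that case $\Theta^2\ge\delta^{c_0}$, so the error terms are negligible compared with $\eta\Theta^2$, and $\Phi_k=\|\av_k\|$. The variance of $\av_{k-1}(p_1,\omega_1)$ is then at most $\eta\Theta^2$. By the lower bound for $S$, we obtain
\begin{equation}\label{res}
\|\av_k(p,\omega)\|\ge\Theta/2,\qquad \int_{B_R(p)}\|\av_{k-1}(Fq)-\av_k(p,\omega)\|^2\,dq\le C\eta\Theta^2.
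\end{equation}
Here and below we omit transported frequencies from the notation.

\subsection{Relative phases}
Let $\dist(y,Z)\le\delta^{\theta/2}$. We say that $(y',\omega')$ is a \emph{neighbor} of $(y,\omega)$ if
\[
\dist(y,y')\le\sigma,\qquad \omega'/\omega=1+O(\delta^c),\qquad \dist(y',hy)+|z(y,hy)|\le\delta^5,
\]
where $h=h_{y,y'}$. Their \emph{relative phase} is $\beta(x)=\omega(x)z(x,hx)$. We write $\|\beta\|$ for its supremum norm on $B_{R_0+1}(y)$. Note that $\beta(y)=O(\delta)$.

Choose $\bar p\in Z$ within $\delta^{\theta/2}$ of $y$. Let $\pi$ be the normal projection from a large ball in $W^u(y)$ to $W^u(\bar p)$.

\begin{lemma}\label{lm:phase}
Suppose that $|\beta|\le\varrho\le1$ on $F^{-1}B_{R_0+1}(Fy)$.
\begin{enumerate}
\item There is $b\in\V_{\bar p}$ such that $\beta=b\circ\pi+O(\delta^c)$ on $B_{3R_1}(y)$. Moreover $\|\beta\|\le C_m\varrho+O(\delta^c)$.
\item $\dist(y,y')\le\sigma^2$.
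\end{enumerate}
\end{lemma}
\begin{proof}
Put $\bar x=h_{y,\bar p}x$. By (\ref{hol}) and H\"older continuity of $c_p(x)$,
\[
\beta(x)=\omega\cdot\big(\zeta_{\bar p,y'}(\bar x)-\zeta_{\bar p,y}(\bar x)\big)\cdot(1+O(\delta^c)).
\]
Proposition \ref{pp:approx} gives $b\in\V_{\bar p}$ with $\beta(x)=(b(\bar x)+O(\delta))(1+O(\delta^c))$. Applying Lemma \ref{lm:Z}(1) to $b\circ F^{-1}\in\V_{F\bar p}$, we bound $b$ by $C_m\varrho+O(\delta)$ on balls of fixed radius. By Lemma \ref{lm:Z}(3), we may then replace $\bar x$ by $\pi x$. This proves (1).

By the definition of a neighbor, $y'$ is within $O(\delta^{5\theta})$ of $W^s_{loc}(y)$. So there is $\bar q\in W^s_{loc}(\bar p)$ within $O(\delta^{\theta^2/2})$ of $y'$. By (1), the center offset between the leaves of $y$ and $y'$ is $O(\delta^{\theta/3})$. Hence the offset between the leaves of $\bar p$ and $\bar q$ is $O(\delta^{\theta^3/3})$ on $B_{R_0}(\bar p)$. Proposition \ref{pp:twist} gives $\dist(\bar p,\bar q)=O(\delta^{\theta^4/6})$, which is much smaller than $\sigma^2$.
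\end{proof}

The next lemma says that the relative phase of two resonant points cannot have intermediate size.

\begin{lemma}\label{lm:sep}
There is $s_0>0$ such that the following holds if $m$ and $\Lambda$ are large and $\eta$ is small. In the setting of Lemma \ref{lm:phase}, suppose $\|\beta\|\le s_0$. Suppose that $p\in B_{R_1}(y)$ and $p'\in B_{R_1}(y')$ are $k$-resonant for their transported frequencies, and that $p'\in B_1(hp)$. Then $\|\beta\|\le C\sqrt\eta$.
\end{lemma}
\begin{proof}
Put $s=\|\beta\|$. We may assume $s\ge\sqrt\eta$. By Lemma \ref{lm:Z}, the function $\tilde b=b\circ\pi$ has $C^\kappa$ norm at most $Cs$ on $B_{3R_1}(y)$.

For $q$ in the ball $B=B_{R_0+1/2}(p)$, let $q'$ be the point of $W^u(y')$ above $q$ in the normal graph. Then $q'\in B_R(p')$. We apply Lemma \ref{lm:transport} to $Fq$ and $Fq'$. The phase there is $\tilde b\circ F^{-1}+O(\delta^c)$, and $\tilde b\circ F^{-1}$ differs from the constant $\tilde b(q)$ by at most $C\vartheta s$ in the $C^\kappa$ norm. Expanding $U$ in powers of $\mathsf D/\Lambda$, we find
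\[
\|\av_{k-1}(Fq')-e^{i\tilde b(q)}\av_{k-1}(Fq)\|\le C(\vartheta+\Lambda^{-1})\,s\,A^*_{k-1}(Fq)+O(\delta^c).
\]

Let $\Theta$ and $\Theta'$ correspond to $p$ and $p'$. The $L^2(B)$ norm of $A^*_{k-1}(Fq)$ is at most $C\Theta$. Hence so is that of $\av_{k-1}(Fq')$, and (\ref{res}) for $p'$ gives $\Theta'\le C\Theta$. Using (\ref{res}) for both points, we get
\[
\big\|e^{i\tilde b}\av_k(p)-\av_k(p')\big\|_{L^2(B)}\le C\big(\sqrt\eta+(\vartheta+\Lambda^{-1})s\big)\Theta.
\]
The left hand side is at least $\|\av_k(p)\|$ times the distance from $e^{i\tilde b}$ to the constants in $L^2(B)$. Since $\beta(y)=O(\delta)$, the oscillation of $\tilde b$ on $B_{R_0+1}(y)$ is at least $s/2$. So, if $s_0$ is small, Lemma \ref{lm:Z}(2) at $\pi p$ bounds this distance below by $s/C$. Thus
\[
s\le C\sqrt\eta+C(\vartheta+\Lambda^{-1})s,
\]
and the lemma follows for large $m$ and $\Lambda$.
\end{proof}

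\subsection{Counting resonant paths}
A time $0\le j<J$ is called \emph{damped} for a path if $(p_j,\omega_j)$ is not $(2J-j)$-resonant.

\begin{lemma}\label{lm:count}
For suitable $A_1,m,\Lambda,\eta$ and some $\xi>0$, the probability that a path has at most $\xi J$ damped times is at most $\delta$.
\end{lemma}
\begin{proof}
Given $m$, choose $\varrho>0$ so that $3C_m\varrho\le s_0$, with $C_m\ge1$ from Lemma \ref{lm:phase}. Then choose $\eta$ so that the bound in Lemma \ref{lm:sep} is at most $\varrho$.

We first sort the paths in question by their set of damped times, by the position of $y_J$ up to $\delta^{6/\theta}$, and by $\log\omega_J$ up to $\delta$. This gives at most $2^J\delta^{-A_0}$ classes, where $A_0$ depends only on $\theta$ and $d$. We refine these classes for $j=J,J-1,\dots,0$ so that any two paths in one class satisfy
\begin{itemize}
\item[$(*)_j$] $y_j$ and $y_j'$, with their frequencies, are neighbors; $\dist(y_j,y_j')\le\sigma^2$; and their relative phase has norm at most $\varrho$.
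\end{itemize}
The condition $(*)_J$ holds at the outset.

Suppose that $(*)_i$ holds for all $i>j$. Then $\dist(y_j,y_j')\le C_m\sigma^2\le\sigma$. At time $J$, the unstable distance from $y'_J$ to $hy_J$ and the center offset $z(y_J,hy_J)$ are $O(\delta^6)$. Under backward iteration the former contracts, and the latter grows by a factor at most $Ce^{\epsilon mJ}$. The ratio of the frequencies is $1+O(\delta+mJ\sigma^\theta)$. Hence $y_j$ and $y_j'$ are neighbors.

The relative phase is invariant under $F$ up to $O(\delta^c)$. So Lemma \ref{lm:phase} applies with $2\varrho$ in place of $\varrho$. It gives $\dist(y_j,y'_j)\le\sigma^2$ and $\|\beta\|\le s_0$. It remains to reduce $\|\beta\|$ to $\varrho$. Fix a reference path in the class.

\emph{Suppose that $j$ is not damped.} Carry the points $p_j'$ to the leaf of the reference path by holonomy, and sort them into sets of diameter at most $1/2$. This splits the class into at most $C$ parts, with $C$ independent of $m$. In each part, $(*)_j$ holds by Lemma \ref{lm:sep}.

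\emph{Suppose that $j$ is damped.} Up to $O(\delta^c)$, the phases relative to the reference path lie in a bounded subset of the finite dimensional space $\V_{\bar p}$. By (\ref{hol}), the relative phase of two paths is the difference of their phases relative to the reference path, again up to $O(\delta^c)$. Hence we obtain $(*)_j$ by splitting the class into at most $C'_m$ parts.

We end with at most $\delta^{-A_0}C^J(C'_m)^{\xi J}$ classes. By (\ref{yq}) and $(*)_j$, a class confines each $q_j$ to a fixed ball in $M$ of radius $2R_1e^{-\lambda_0m}$. The density of $S$ is bounded, so the probability of a class is at most $(Ce^{-\lambda_0m})^J$. Choose $m$ large and then $\xi$ small. The total probability is then at most
\[
\delta^{-A_0}e^{-\lambda_0mJ/2}\le\delta^{\lambda_0A_1/2-A_0}.
\]
This is at most $\delta$ if $A_1\ge2(A_0+1)/\lambda_0$, which is a uniform condition.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pp:high}]
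We iterate (\ref{sub}), gaining a factor $1-\eta$ at each damped time. Since $\Phi_J$ is bounded,
\[
\Phi_{2J}(p,\omega)^2\le C\,\E(1-\eta)^{\#\{\text{damped times}\}}+CJ\delta^{c_0}\le C\big((1-\eta)^{\xi J}+\delta+J\delta^{c_0}\big).
\]
The right hand side is bounded by a positive power of $\delta$.
\end{proof}

\section{Convergence to equilibrium}\label{s:end}
\subsection{A coupling}
\begin{lemma}\label{lm:couple}
Let $p\in Z$ and $\dist(p,p')\le\delta$, with $\delta$ small. The distributions at time $2J(\delta)$ of the chains from $p$ and $p'$ can be coupled so that the two points are $\delta^2$-close with probability at least $1-C\delta^c$.
\end{lemma}
\begin{proof}
By Kantorovich duality for the metric $\min\{1,\delta^{-2}\dist\}$, it suffices to prove that $|P^{2J}w(p)-P^{2J}w(p')|\le C\delta^c$ for $w$ as in (\ref{w}).

Put $\Psi(t)=\Lambda^{-1}\psi(t/\Lambda)\cos t$, and define a Schwartz function $\phi$ of integral one by
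\[
\hat\phi(\tau)=\frac1{C_\Psi}\int_0^1\hat\Psi(\tau/\omega)\,\frac{d\omega}\omega\quad(\tau\ne0),\qquad C_\Psi=\int_0^\infty\hat\Psi(1/\omega)\,\frac{d\omega}\omega.
\]
Consider the smoothed averages
\[
I(p,\omega)=\iint w_{2J}\big(\gamma_x(t/\omega(x))\big)\,\phi(t)\,dt\,d\m_{p,2J}(x).
\]
Then $C_\Psi\,\omega\,\partial_\omega I$ is the real part of the component $l=0$ of $\av_{2J}(p,\omega)$. So Proposition \ref{pp:high} gives
\[
I(p,\delta^{-3})=I(p,\delta^{-\theta/2})+O(\delta^c).
\]
Along center leaves, $w_{2J}$ has Lipschitz constant at most $\delta^{-2}e^{2\epsilon mJ}$. Hence $I(p,\delta^{-3})=P^{2J}w(p)+O(\delta^c)$. Both estimates hold for $p'$ as well.

At the frequency $\delta^{-\theta/2}$, the relative phase of $p$ and $p'$ is $O(\delta^{\theta/2})$. The proof of Lemma \ref{lm:transport}, with the window $\phi$, therefore shows that $I(p',\delta^{-\theta/2})=I(p,\delta^{-\theta/2})+O(\delta^c)$.
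\end{proof}

\subsection{Proof of Theorem \ref{th:main}}
Let $u$ be real with $\|u\|_{C^a}\le1$. Define
\[
e_n(\delta)=\sup\{|P^nu(p)-P^nu(p')|\mid p\in Z,\ p'\in M,\ \dist(p,p')\le\delta\},\qquad e_n=e_n(\infty).
\]
The chain preserves $Z$. Hence, for small $\delta$, Lemma \ref{lm:couple} gives
\begin{equation}\label{e1}
e_{n+2J(\delta)}(\delta)\le e_n(\delta^2)+C\delta^ce_n.
\end{equation}
By Lemma \ref{lm:hol} and (\ref{TV}), we also have
\begin{equation}\label{e2}
e_n(\delta)\le C\delta^c\qquad\text{for }n\le2J(\delta).
\end{equation}

Fix $n_*$ and put $H=\max_{n\le n_*}e^{\gamma n}e_n$. For $n\le n_*$, apply (\ref{e1}) with $\delta_i=\delta^{2^i}$, $i=0,1,\dots$, until (\ref{e2}) becomes applicable. Since $\sum_{l\le i}2J(\delta_l)\le C\log(1/\delta_i)$, we obtain, for all sufficiently small $\gamma$,
\[
e_n(\delta)\le C(H+1)e^{-\gamma n}\sum_{i\ge0}\delta_i^{c-C\gamma}\le C(H+1)\delta^{c/2}e^{-\gamma n}.
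\]
Fix $\delta$ so that the last coefficient $C\delta^{c/2}$ is at most $1/2$.

After a bounded number of steps, the distribution of the chain has density bounded below on an unstable ball of radius $R_*+1$. The chain can also follow any orbit segment of given length, to a given precision, with probability bounded below. So Lemma \ref{lm:cross} provides $N$ and $\rho>0$ such that two independent chains, from any two points, are $\delta$-close at time $N$ with probability at least $\rho$. Thus
\[
e_{n+N}\le(1-\rho)e_n+\rho\,e_n(\delta)\le\big((1-\rho/2)H+1\big)e^{-\gamma n}.
\]
Choose $\gamma$ so small that $e^{\gamma N}(1-\rho/2)<1$. Then $H$ is bounded independently of $n_*$. Consequently $\osc_MP^nu\le Ce^{-\gamma n}$, and $P^nu$ converges at this rate to a constant. We write the constant as $\int u\,d\mu$, which defines a probability measure $\mu$.

It remains to remove the noise. The affine volume has a smooth density, so we may use it in (\ref{main}). Let $S_j$ be the kernel $S$ pulled back to $W^u(p)$ by $F^j$. It is a symmetric Markov kernel of range $O(e^{-\lambda_0mj})$. Therefore
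\[
\int g\cdot(P^nu)\circ F^n=\int(S_{2n-1}\cdots S_ng)\cdot u\circ F^{2n}
\]
and
\[
\|S_{2n-1}\cdots S_ng-g\|_{L^1}\le\sum_{j\ge n}\|S_jg-g\|_{L^1}\le Ce^{-a\lambda_0mn}\|g\|_{C^a}.
\]
This proves (\ref{main}) for the times divisible by $2m$.

Finally, $f$ has a $u$-Gibbs measure, and any such measure has H\"older conditional densities \cite{PS}. Integrating the estimate just proved over its plaques and using invariance, we see that it equals $\mu$. In particular $\mu$ is $f$-invariant. Replacing $u$ by $u\circ f^i$, $0\le i<2m$, we obtain (\ref{main}) for all $n$. \qed

\end{document}
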